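# Mapping sets of reals onto the reals when the continuum is large

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miller proved in 1983 that in the iterated Sacks model, where $\mathfrak c=\aleph_2$, every set of reals of size $\mathfrak c$ maps continuously onto $[0,1]$. We prove that this statement is consistent with $\mathfrak c=\aleph_3$, and with $\mathfrak c$ arbitrarily large. In the same models, the strong measure zero sets are exactly the sets of size less than $\mathfrak c$. The proof replaces countable support iteration by a generically constructed ccc iteration.

## 1. Introduction

A set of reals of size $\mathfrak c$ need not contain a Cantor set. One can still ask for a perfect set property for arbitrary sets, with images in place of subsets:

> **(M)** For every $X\subseteq2^\omega$ of size $\mathfrak c$ there is a continuous $f:2^\omega\to2^\omega$ with $f[X]=2^\omega$.

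This fails under CH and under Martin's Axiom. The known positive results are as follows.

- Miller [11] proved (M) in the iterated Sacks model.
- Corazza [7] obtained (M) together with the *generalized Borel conjecture*: the strong measure zero sets are exactly those of size $<\mathfrak c$. See also [9].
- Ciesielski and Shelah [6] obtained (M) with all sets of size $<\mathfrak c$ meager.
- Ciesielski and Pawlikowski [5] derived (M) from the Covering Property Axiom.

In his study of perfect set properties, Medini [10, §5] deduced from (M) that $2^\omega$ has the *$(\mathfrak c,\mathfrak c)$-Grinzing property*: every subset of size $\mathfrak c$ has $\mathfrak c$ subsets of size $\mathfrak c$ with pairwise disjoint closures.

All of these results have $\mathfrak c=\aleph_2$. To my knowledge, it has remained open whether (M), or the generalized Borel conjecture, is consistent with $\mathfrak c>\aleph_2$. The obstacle is a familiar one (see [3]). Countable support iterations do not give $\mathfrak c>\aleph_2$, while the usual finite support iterations produce counterexamples to (M).

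**Theorem.** *Let $\kappa=\kappa^{<\kappa}>\aleph_1$. There is a cofinality-preserving forcing extension in which $\mathfrak c=\kappa^+$ and the following hold.*

1. *(M) holds. Moreover, for every $X\subseteq\mathbb R$ of size $\mathfrak c$ there is a uniformly continuous $f:\mathbb R\to[0,1]$ with $f[X]=[0,1]$.*
2. *A set of reals has strong measure zero if and only if it has size $<\mathfrak c$.*
3. *Martin's Axiom holds for σ-linked posets and fewer than $\kappa$ dense sets, and $\mathfrak p=\mathfrak d=\kappa$.*

Over a model of GCH, $\kappa$ can be any regular cardinal above $\aleph_1$. No large cardinals are used.

**Corollary.** *It is consistent with arbitrarily large continuum that $2^\omega$ has the $(\mathfrak c,\mathfrak c)$-Grinzing property and that every separable metrizable space of size $\mathfrak c$ maps continuously onto $[0,1]$.*

**Method.** We add a ccc iteration of length $\kappa^+$ by approximations of size $<\kappa$. An approximation may later be enlarged at any level, including the lowest. We require that all its finite tree-shaped powers be ccc and embed completely into those of any enlargement. This prevents the levels from collapsing, and it leaves enough freedom to arrange two properties.

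- Every real is mapped to every real of lower level by a continuous function of level $0$ (§5).
- Any set containing one real of each level in a stationary set of ordinals of cofinality $\kappa$ maps continuously onto $2^\omega$ (§6).

Together these give (M).

Several ingredients have precedents. Shelah [12] builds ccc forcings for large continuum from small approximations. Preservation of projections is Brendle's notion of correctness [4]. Perfect sets of mutually generic filters and tree-shaped iterations occur in work on Jensen's forcing and its relatives [1, 8, 14]. Abraham and Geschke [2] covered the plane by fewer than $\mathfrak c$ continuous functions and their inverses, with $\mathfrak c$ large. The plan of choosing $f$ first and then forcing it to take a prescribed value is Miller's.

**Conventions.** Fix $\kappa$ as in the theorem and put $\lambda=\kappa^+$. *Small* means of size $<\kappa$. The letters $\beta,\gamma,\delta,\zeta,\eta,\xi$ denote ordinals below $\lambda$. Smaller conditions are stronger, $A^+=A\setminus\{0\}$, and $\simeq$ denotes forcing equivalence. Continuous functions are identified with their codes. We use the standard fact that a real lying in two mutually generic extensions of a model lies in that model.

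## 2. Towers and their powers

A **tower** is a Boolean algebra $A$ with an increasing sequence of subalgebras $(A_\xi)_{\xi<\lambda}$, whose union is $A$, such that for all $a$ and $\xi$ there is a least element $\pi_\xi(a)\in A_\xi$ above $a$. No continuity is required at limits. We have

$$\pi_\eta\pi_\xi=\pi_{\min(\eta,\xi)},\qquad \pi_\xi(a\wedge c)=\pi_\xi(a)\wedge c\quad(c\in A_\xi).$$

Thus $A_\xi$ is a regular subalgebra of $A$. An ultrafilter $U$ on $A_\xi$ extends to an ultrafilter containing $a$ exactly when $\pi_\xi(a)\in U$. The quotient forcing is $A/U=\{a:\pi_\xi(a)\in U\}$.

A **subtower** is a subalgebra closed under every $\pi_\xi$, with the induced levels. Each $A_\gamma$ is a subtower.

A **pattern** is a finite nonempty tree $\tau$, in the graph-theoretic sense, with edges labelled by ordinals below $\lambda$. A **$\tau$-family** on $A$ is a family $(U_i)_{i\in\tau}$ of ultrafilters such that $U_i\cap A_\xi=U_j\cap A_\xi$ whenever $i$ and $j$ are joined by an edge labelled $\xi$. It *realizes* the tuple $\bar a=(a_i)_{i\in\tau}$ if $a_i\in U_i$ for all $i$.

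Let $A^\tau$ be the set of realizable tuples, ordered coordinatewise. Two tuples are compatible exactly when their coordinatewise meet belongs to $A^\tau$.

**Lemma 1.** *Let $i$ be a leaf of $\tau$, joined to $j$ by an edge labelled $\xi$, and let $\tau'=\tau\setminus\{i\}$.*

*(a) $\bar a\in A^\tau$ if and only if deleting $a_i$ and replacing $a_j$ by $a_j\wedge\pi_\xi(a_i)$ gives an element of $A^{\tau'}$.*

*(b) $A^\tau\simeq A^{\tau'}*A/(\dot H_j\cap A_\xi)$, where $\dot H_j$ is the filter added in coordinate $j$.*

*Proof.* Part (a) is the criterion for extending ultrafilters. By (a), the tuples with $a_j\le\pi_\xi(a_i)$ are dense in $A^\tau$. They are also dense in the two-step iteration. ∎

By induction, a generic filter on $A^\tau$ consists of the tuples realized by a $\tau$-family of $A$-generic filters. We call such a family **$\tau$-generic**. By (a), membership in $A^\tau$ is absolute between models, and between a tower and a subtower.

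**Definition.** A tower $A$ is **good** if every $A^\tau$ is ccc. We write $A\sqsubseteq B$ if $A$ is a subtower of $B$ and every $A^\tau$ is a complete suborder of $B^\tau$. The last condition says that $\tau$-generic families for $B$ restrict to $\tau$-generic families for $A$.

We use two remarks throughout.

**(R1)** The relation $\sqsubseteq$ is transitive. Subtowers of good towers are good. If $A\sqsubseteq D$ and $B$ is a subtower of $D$ containing $A$, then $A\sqsubseteq B$.

**(R2)** If $B$ is a dense subtower of $D$, then $B^\tau$ is dense in $D^\tau$. Indeed, realize a given tuple by a generic family, and choose smaller elements of $B$ in its members. We therefore identify generic families and names for $B$ and $D$.

If $D$ is good, each decreasing sequence $(\pi_\xi(d))_\xi$ takes only countably many values. So if $D$ also has a small dense subset, every small subset of $D$ lies in a small dense subtower. When a construction must produce a small tower, we pass to such a subtower containing the data under discussion.

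### Factoring at a level

A pattern is **$\gamma$-high** if all its labels are at least $\gamma$. The **$\gamma$-blocks** of $\tau$ are the components left after deleting the edges with labels below $\gamma$. A $\tau$-family $(U_i)$ on $A_\gamma$ is constant on each $\gamma$-block $\sigma$, and we write $U_\sigma$ for its value.

For a $\gamma$-high pattern $\sigma$ and an ultrafilter $U$ on $A_\gamma$, let $A^\sigma/U$ consist of the tuples realized by $\sigma$-families whose members extend $U$.

**Lemma 2.** *(a) $A_\gamma\sqsubseteq A$, and*

$$A^\tau\simeq(A_\gamma)^\tau*\prod_\sigma A^\sigma/\dot U_\sigma,$$

*where $\sigma$ ranges over the $\gamma$-blocks of $\tau$.*

*(b) Suppose that $A$ is good and $(U_i)$ is $\tau$-generic for $A_\gamma$. In $V[(U_i)]$, every finite product of posets $A^\rho/U_i$, with $\rho$ $\gamma$-high, is ccc.*

*Proof.* (a) Given a tuple $\bar a$ and a block $\sigma$, remove leaves of $\sigma$ as in Lemma 1(a) until one entry remains, and apply $\pi_\gamma$ to it. The result $a_\sigma^*\in A_\gamma$ satisfies

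$$\bar a{\restriction}\sigma\in A^\sigma/U\iff a^*_\sigma\in U.$$

Put $a_i^*=a_\sigma^*$ for $i\in\sigma$. A $\tau$-family on $A_\gamma$ can be lifted to $A$ separately on each block, because the edges between blocks have labels below $\gamma$. Hence $\bar a$ and $\bar a^*$ are compatible with the same elements of $(A_\gamma)^\tau$. So $\bar a^*$ is a reduction of $\bar a$, and the quotient is the displayed product.

(b) For each factor $A^\rho/U_i$, attach a copy of $\rho$ to $i$ by an edge labelled $\gamma$. Call the resulting pattern $\tau'$. Then $(A_\gamma)^{\tau'}\simeq(A_\gamma)^\tau$. The given product is a factor of the quotient of $A^{\tau'}$ described in (a), and this quotient is ccc because $A^{\tau'}$ is. ∎

## 3. Insertion and amalgamation

Suppose that $A=A_\gamma$ and that $\dot Q$ is an $A$-name for a poset. Let $A*_\gamma\dot Q$ be the Boolean completion $B$ of $A*\dot Q$, with the following levels. For $\eta<\gamma$, $B_\eta$ is the complete subalgebra generated by $A_\eta$. For $\eta\ge\gamma$, $B_\eta=B$.

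**Lemma 3.** *We have $A\sqsubseteq B$ and $B^\tau\simeq A^\tau*\prod_\sigma\dot Q^{H_\sigma}$, with one factor for each $\gamma$-block $\sigma$.*

*Proof.* Since $A_\eta$ is dense in $B_\eta$ for $\eta<\gamma$, $A$ is a subtower. Build $\tau$ one leaf at a time, using Lemma 1(b).

An edge labelled at least $\gamma$ adds nothing. An edge from $j$ to a new vertex $i$, labelled $\eta<\gamma$, adds a generic $H_i$ for $A/(H_j\cap A_\eta)$ and then a generic for $\dot Q^{H_i}$. The first of these posets belongs to the extension by the earlier $A$-generics. By the product lemma, it commutes with the earlier copies of $\dot Q$. ∎

Call $A$ **$\gamma$-prepared** if $A_\gamma$ forces that $A^\sigma/\dot U$ is σ-centered for every $\gamma$-high pattern $\sigma$. This property passes to dense subtowers, by the argument in (R2).

**Lemma 4.** *Suppose that $A_\gamma\sqsubseteq C=C_\gamma$. There is a tower $D$, the **amalgam**, such that:*

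- *$A\sqsubseteq D$, $D_\gamma=C$, and $A\cap C=A_\gamma$;*
- *$D_\eta$ is generated by $C\cup A_\eta$ for $\eta\ge\gamma$;*
- *$D^\sigma/U\simeq A^\sigma/(U\cap A_\gamma)$ for every $\gamma$-high $\sigma$ and every ultrafilter $U$ on $C$.*

*If $C$ is good and $A$ is $\gamma$-prepared, then $D$ is good.*

*Proof.* Let $D$ be the free product of $C$ and $A$ amalgamated over $A_\gamma$. Its ultrafilters correspond to the pairs of ultrafilters on $C$ and $A$ that agree on $A_\gamma$. Its elements are finite joins of elements $c\wedge a$, and $c\wedge a\neq0$ exactly when $c\wedge\pi_\gamma(a)\ne0$.

Put $D_\eta=C_\eta$ for $\eta\le\gamma$, and define the higher levels as in the statement. The criterion for being nonzero gives

$$\pi_\eta(c\wedge a)=\begin{cases}c\wedge\pi_\eta(a)&\eta\ge\gamma,\\ \pi_\eta(c\wedge\pi_\gamma(a))&\eta<\gamma.\end{cases}$$

So $D$ is a tower with subtowers $A$ and $C$.

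The $\sigma$-families on $D$ extending $U$ correspond exactly to those on $A$ extending $U\cap A_\gamma$. The tuples $(c\wedge a_i)_i$ with $c\in U$ and $\bar a\in A^\sigma/(U\cap A_\gamma)$ are dense in $D^\sigma/U$, and their compatibility depends only on $\bar a$. This proves the third assertion. By Lemma 2,

$$D^\tau\simeq C^\tau*\prod_\sigma A^\sigma/(\dot U_\sigma\cap A_\gamma).\tag{1}$$

Since $A_\gamma\sqsubseteq C$, a generic for (1) restricts to a generic for the factorization of $A^\tau$ in Lemma 2. Hence $A\sqsubseteq D$. The last assertion also follows from (1), because σ-centeredness is upward absolute and is preserved by finite products. ∎

**Lemma 5.** *For every small good $A$ and every $\gamma$ there is a small good $\gamma$-prepared $D\sqsupseteq A$ such that $D_\eta=D_\gamma$ whenever $\eta\geq\gamma$ and $A_\eta=A_\gamma$.*

*Proof.* There are fewer than $\kappa$ distinct algebras $A_\xi$. So a small set of $\gamma$-high patterns $\rho$ represents all the posets $A^\rho/U$. Let $\dot Q$ name the finite support product of $\omega$ copies of each of them. This forcing makes each $A^\rho/U$ σ-centered, since its $\omega$ generic filters cover it.

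Let $D$ be the amalgam of $A$ and $A_\gamma*_\gamma\dot Q$. It is $\gamma$-prepared by Lemma 4. By (1) and Lemma 3, $D^\tau$ is equivalent to $(A_\gamma)^\tau$ followed by a finite support product of posets $A^\rho/U_i$. All finite subproducts are ccc by Lemma 2(b), so $D$ is good. It has a small dense subset, and (R2) applies. ∎

## 4. The model

Let $\mathbb A$ consist of the small good towers $A$ whose underlying set is contained in $\lambda\times\kappa$ and satisfies

$$A_\eta=A\cap((\eta+1)\times\kappa)\quad\text{for all }\eta.$$

Use fixed elements for $0$ and $1$. A condition $B$ is stronger than $A$ if $A\sqsubseteq B$. Any small good extension of a condition becomes a condition after its new elements are renamed.

**Lemma 6.** *$\mathbb A$ is ${<}\kappa$-distributive and $\lambda$-cc.*

*Proof.* Consider a continuous $\sqsubseteq$-chain of conditions of length $<\kappa$. For each $\tau$, the $\tau$-th powers form a continuous chain of ccc posets, each a complete suborder of the later ones. The union of such a chain is ccc, by the Solovay–Tennenbaum theorem on direct limits [13], and each member is a complete suborder of the union. So the union of the conditions extends them all. We can therefore meet fewer than $\kappa$ dense open sets by taking unions at limits.

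For the chain condition, let conditions $A(\delta)$ be given for the ordinals $\delta$ of cofinality $\kappa$. By Lemma 5, we may assume that for some $\gamma_\delta<\delta$ the tower $A(\delta)$ is $\gamma_\delta$-prepared and its levels are constant on $[\gamma_\delta,\delta)$. By Fodor's lemma and $\kappa^{<\kappa}=\kappa$, both $\gamma_\delta=\gamma$ and $A(\delta)_\gamma$ are constant on a stationary set.

Choose $\delta<\delta'$ in this set such that $A(\delta)=A(\delta)_\beta$ for some $\beta\in[\gamma,\delta')$. Then $A(\delta')$ is $\beta$-prepared and $A(\delta')_\beta\sqsubseteq A(\delta)$. The amalgam at $\beta$ extends both conditions. ∎

Let $G$ be $\mathbb A$-generic and let $P=\bigcup G$, a tower in $V[G]$.

Every small set $Y\subseteq P$ is contained in a member of $G$. Indeed, $Y\in V$. For each $y\in Y$, the conditions that contain $y$ or have no extension containing $y$ form a dense open set, and $G$ meets the intersection of these sets. Since $\kappa>\aleph_1$, it follows that $P$ is ccc. Also, every $A\in G$ is a regular subalgebra of $P$.

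Let $H$ be $P$-generic over $V[G]$, and put

$$W=V[G][H],\qquad W_\eta=V[G][H\cap P_\eta].$$

All cofinalities are preserved. By the ccc, every real belongs to some $W_\eta$, and we call the least such $\eta$ its **level**. Every bounded subset of $\kappa$ in $W_\eta$ has an $A_\eta$-name in $V$ for some $A\in G$. Since $|P_\eta|\le\kappa$, each $W_\eta$ has at most $\kappa$ reals.

Density arguments take place among the pairs $(A,a)$ with $A\in\mathbb A$ and $a\in A^+$. These are dense in $\mathbb A*\dot P$.

**Lemma 7.** *For every $\delta>0$ there is a real of level $\delta$. Hence $\mathfrak c=\lambda$ in $W$.*

*Proof.* Extend a given condition to a $\delta$-prepared $A$. Insert Cohen forcing into $A_\delta$ at level $\delta$, and amalgamate the result with $A$. By Lemmas 3 and 4, we get a condition $B$ with a $B_\delta$-name $\dot e$ for a real outside $V[\dot H\cap B_\eta]$ for all $\eta<\delta$.

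Suppose that $D\sqsupseteq B$ and that $d\in D^+$ forces $\dot e$ to equal a $D_\eta$-name, where $\eta<\delta$. Take a generic family $(H_0,H_1)$ realizing $(d,d)$, for the pattern with one edge labelled $\eta$. Then $\dot e^{H_0}=\dot e^{H_1}$. Since $B\sqsubseteq D$, the filters $H_0\cap B$ and $H_1\cap B$ are mutually generic over $V[H_0\cap B_\eta]$. The common value therefore lies in that model, a contradiction. ∎

**Lemma 8.** *In $W$, Martin's Axiom holds for σ-linked posets and fewer than $\kappa$ dense sets.*

*Proof.* As usual, it suffices to consider small posets. Such a poset, a witness to its σ-linkedness, and the dense sets have $A$-names for some $A\in G$.

For any condition $A=A_\gamma$ with such a name $\dot Q$, the tower $A*_\gamma\dot Q$ is good by Lemma 3, because finite products of σ-linked posets are ccc. It has a small dense subset and adds the required filter. Apply density. ∎

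## 5. Decoding reals of lower level

**Lemma 9.** *Let $A$ be small and good, and let $\zeta<\xi$. Let $\dot x$ be an $A_\xi$-name and $\dot z$ an $A_\zeta$-name for elements of $2^\omega$. Suppose that $a\in A^+$ forces $\dot x\notin V[\dot H\cap A_\eta]$ for all $\eta<\xi$. Then there are a small good $B\sqsupseteq A$ and a $B_0$-name $\dot g$ for a continuous map $2^\omega\to2^\omega$ such that some element of $B^+$ below $a$ forces $\dot g(\dot x)=\dot z$.*

*Proof.* Put $a_0=\pi_\xi(a)$. The hypothesis on $\dot x$ depends only on $\dot H\cap A_\xi$, so $a_0$ also forces it.

**Auxiliary trees.** Let $\eta<\xi$ and $b\in A^+$, and let $U$ be $A_\eta$-generic with $\pi_\eta(b)\in U$. In $V[U]$ we form two kinds of perfect subtrees of $2^{<\omega}$.

**(T1)** If $\pi_\eta(b\wedge a_0)\in U$, let $T(b,\eta)$ consist of the nodes $\nu$ such that some $b'\le b\wedge a_0$ in $A/U$ forces $\nu\subseteq\dot x$. This tree is perfect. Otherwise, some such $b'$ would force over $V[U]$ that $\dot x$ is an isolated branch, which belongs to $V[U]$.

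**(T2)** Let $\dot T_1,\dots,\dot T_n$ be $A$-names for perfect trees. Choose a decreasing sequence below $b$ in $A/U$ that decides all their finite levels and supplies a splitting node above each node placed in them. This gives perfect trees $T_1^*,\dots,T_n^*$ with the following property. For every $m$, some $b'\le b$ in $A/U$ forces that the first $m$ levels of each $\dot T_l$ are those of $T_l^*$.

Fix $A_\eta$-names for these trees, with value $2^{<\omega}$ in the cases not covered. There are fewer than $\kappa$ distinct algebras $A_\eta$. So there is a small set $\mathcal T$ of names for perfect trees that is closed under (T1) and (T2), each member being an $A_\eta$-name for some $\eta<\xi$.

**The forcing.** A *stem* is a finite sequence $s=(O_j)_{j<m}$ of clopen subsets of $2^\omega$. For $v\in2^\omega$, define $s(v)\in2^m$ by $s(v)(j)=1$ iff $v\in O_j$.

A *promise* is a pair $(k,\dot T)$ with $\dot T\in\mathcal T$, or a pair $(k,*)$, where $k\in\omega$. Given an $A$-generic $H$, a stem $s$ of length $m\ge k$ *keeps*

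- $(k,\dot T)$ if every function $[k,m)\to2$ equals $s(v){\restriction}[k,m)$ for some branch $v$ of $T$;
- $(k,*)$ if $a_0\notin H$ or $s(x){\restriction}[k,m)=z{\restriction}[k,m)$.

Whether $s$ keeps a tree promise depends on only finitely many levels of the tree.

Let $L$ consist of the triples $(b,s,F)$, where $b\in A^+$, $s$ is a stem, $F$ is a finite set of promises, and $b$ forces that $s$ keeps them. Put $(b',s',F')\le(b,s,F)$ if $b'\le b$, $s'\supseteq s$ and $F'\supseteq F$.

Let $L_\eta$ consist of the triples in which $b\in A_\eta$, all trees are $A_\eta$-names, and, if $\eta<\xi$, no $*$ occurs. Compatibility in $L_\eta$ agrees with compatibility in $L$. Indeed, if $(b,t,F)$ extends two members of $L_\eta$ with promise sets $F_1,F_2$, then so does $(\pi_\eta(b),t,F_1\cup F_2)$.

**Claim.** *Every $p=(b,s,F)\in L$ has a reduction to $L_\eta$ of the form $p'=(\pi_\eta(b),s,F')$. That is, every $q\le p'$ in $L_\eta$ is compatible with $p$.*

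*Case 1: $\eta\ge\xi$.* Take $F'=F$. If $q=(c,t,F'')\le p'$, then $(b\wedge c,t,F'')$ extends $p$ and $q$.

*Case 2: $\eta<\xi$ and $F$ has only tree promises.* Replace each $(k_l,\dot T_l)$ by $(k_l,\dot T_l^*)$, using (T2). By the property in (T2), $p'$ is a condition.

Given $q=(c,t,F'')\le p'$, take an $A_\eta$-generic $U$ containing $c$. Then $t$ keeps the promises for the trees $T^*_l$. So some $b'\le b$ in $A/U$ forces that $t$ keeps $F$. Now $(b'\wedge c,t,F\cup F'')$ extends $p$ and $q$.

*Case 3: $\eta<\xi$ and $*$ occurs in $F$.* Choose $\beta\in[\max(\eta,\zeta),\xi)$ such that all trees in $F$ are $A_\beta$-names. Reductions compose, so by Case 2 it suffices to find a reduction of the required form to $L_\beta$. Let $F'$ consist of the tree promises of $F$ together with $(|s|,\dot T(b,\beta))$.

Let $q=(c,t,F'')\le(\pi_\beta(b),s,F')$ in $L_\beta$, and take an $A_\beta$-generic $U$ containing $c$. If $\pi_\beta(b\wedge a_0)\notin U$, put $b'=b\wedge\neg a_0\in A/U$.

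Otherwise, strengthen $c$ within $U$ to decide $\dot z{\restriction}|t|$. The new promise gives a branch $v$ of $T(b,\beta)$ such that $t(v)$ agrees with $z$ on $[|s|,|t|)$. Choose $b'\le b\wedge a_0$ in $A/U$ forcing $t(\dot x)=t(v)$.

In either case, $(b'\wedge c,t,F\cup F'')$ extends $p$ and $q$. The claim is proved.

Let $B$ be the completion of $L$, and let $B_\eta$ be the complete subalgebra generated by its complete suborder $L_\eta$. Identify $b\in A^+$ with $(b,\emptyset,\emptyset)$, which is a complete embedding. Every $(c,t,F)\in L_\eta$ with $c\le\pi_\eta(b)$ is compatible with $b$. So projections are preserved, and $A$ is a subtower of $B$.

**The function.** Stems can always be lengthened. Given $(b,s,F)$, work in an extension by a generic containing $b$. The tree promises determine finitely many nonempty perfect sets of the form

$$\{v\in[T]:s(v){\restriction}[k,|s|)=\varepsilon\}.$$

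Choose a clopen set $O$ that splits each of them and contains $x$ exactly when $z(|s|)=1$. Some $b'\le b$ forces that $s^\frown O$ keeps $F$.

The conditions $(1,s,\emptyset)\in L_0$ therefore determine an infinite sequence $(O_j)$. Define $g(v)(j)=1$ iff $v\in O_j$. This gives a $B_0$-name for a continuous function, and $(a,\emptyset,\{(0,*)\})$ forces $\dot g(\dot x)=\dot z$.

**The powers.** Call a tuple $((b_i,s,F_i))_{i\in\tau}$ from $L$ *aligned* if its stems are equal and $\bar b\in A^\tau$.

Every aligned tuple $\bar p$ belongs to $B^\tau$. To see this, let $i$ be a leaf joined to $j$ with label $\eta$. By the claim, $p_j\wedge\pi_\eta(p_i)$ lies above a condition $(b_j\wedge\pi_\eta(b_i),s,F_j\cup F')$. Putting this condition at $j$ gives an aligned tuple on $\tau\setminus\{i\}$. Now use induction and Lemma 1(a).

Aligned tuples are dense in $B^\tau$. Realize a given tuple by a generic family $(K_i)$, and choose $(b_i,s_i,F_i)\in K_i$ below its entries. All the $K_i$ agree on $B_0$, so they give the same sequence $(O_j)$. Let $s$ be an initial segment of it that extends every $s_i$. Each $K_i$ contains an extension $(b_i',t_i,F_i')$ of the chosen condition with $t_i\supseteq s$. Then $((b_i',s,F_i))_i$ lies below the given tuple. It is aligned, because $(K_i\cap A)$ realizes $\bar b'$.

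Two aligned tuples with the same stem and compatible parts in $A^\tau$ are compatible. There are only countably many stems, so $B^\tau$ is ccc. The part $\bar b$ of an aligned tuple is a reduction to $A^\tau$, since strengthening it in $A^\tau$ leaves the tuple aligned. Thus $B$ is good and $A\sqsubseteq B$. Finally, $L$ is small, so (R2) applies. ∎

**Proposition 10.** *In $W$, if $x,z\in2^\omega$ and $z$ has lower level than $x$, then $g(x)=z$ for some continuous $g:2^\omega\to2^\omega$ coded in $W_0$.*

*Proof.* Densely many pairs $(A,a)$ decide the two levels $\zeta<\xi$ and supply an $A_\zeta$-name for $z$ and an $A_\xi$-name for $x$. Since $V[H\cap A_\eta]\subseteq W_\eta$, Lemma 9 applies to each such pair. ∎

## 6. Mapping onto the Cantor set

Let $Z=\omega\times2^\omega\times2^\omega$ and $Z_n=\{n\}\times2^\omega\times2^\omega$. For a poset $E$ with greatest element $1$, let $R(E)$ consist of the locally constant maps $r:Z\to E$ that equal $1$ on all but finitely many $Z_n$, ordered pointwise. These maps have finite descriptions, and $R(E)$ is a countable union of copies of finite powers of $E$.

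For a filter $\Gamma\subseteq R(E)$ and a point $w\in Z$ in any outer model, put

$$H(\Gamma,w)=\{a\in E:r(w)\le a\text{ for some }r\in\Gamma\}.$$

**Lemma 11.** *Let $\Gamma_1\times\dots\times\Gamma_k$ be generic over $M$ for $R(E_1)\times\dots\times R(E_k)$.*

*(a) For distinct pairs $(l_1,w_1),\dots,(l_n,w_n)$ in any outer model, $\prod_iH(\Gamma_{l_i},w_i)$ is generic over $M$ for $\prod_iE_{l_i}$.*

*(b) For every $a\in E_l$ there is $n$ such that $a\in H(\Gamma_l,w)$ for all $w\in Z_n$.*

*Proof.* (a) Let $\mathcal D\in M$ be dense open in the product. Choose basic clopen sets $N_i\ni w_i$ such that $N_i\cap N_j=\emptyset$ whenever $i\neq j$ and $l_i=l_j$. It suffices to show, in $M$, that densely many $\bar r$ satisfy $(r_{l_i}(v_i))_i\in\mathcal D$ for all choices of $v_i\in N_i$.

Given $\bar r$, partition each $N_i$ into finitely many clopen pieces on which $r_{l_i}$ is constant. Go through the finitely many ways of selecting one piece from each $N_i$. Each time, strengthen the values on the selected pieces so as to enter $\mathcal D$.

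(b) Any condition can be given the constant value $a$ on an unused $Z_n$. ∎

**Lemma 12.** *Let $\delta$ be a limit ordinal and $\gamma<\delta$. Let $A=A_\delta$ be small and good, with $A_\eta=A_\gamma$ for $\gamma\le\eta<\delta$. Suppose that $a\in A^+$ forces $\dot z\in2^\omega\setminus V[\dot H\cap A_\gamma]$. Then there are a small good $C^\circ=C^\circ_\gamma\sqsupseteq A_\gamma$, a nonzero $c^\circ\le\pi_\gamma(a)$ in $C^\circ$, and a $C^\circ$-name $\dot f$ for a continuous map $2^\omega\to2^\omega$ with the following property.*

*Suppose that $C\sqsupseteq C^\circ$ is small and good, and that $C=C_\beta$ for some $\beta\in[\gamma,\delta)$. Let $c\le c^\circ$ be in $C^+$, and let $\dot y$ be a $C$-name for an element of $2^\omega$. Then there is a small good $D=D_\delta\sqsupseteq C$, containing a copy of $A$ over $A_\gamma$, such that $A\sqsubseteq D$ and some nonzero $d\le c\wedge a$ forces $\dot f(\dot z)=\dot y$.*

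*Proof.* Put $C^\circ=A_\gamma*_\gamma R(A/\dot U)$, and write $\Gamma$ for the generic of the second step. A finite product $\prod_\sigma R(A/U_\sigma)$ is a countable union of finite products of the posets $A/U_\sigma$. So $C^\circ$ is good by Lemmas 2(b) and 3. It has a small dense subset.

Let $c^\circ=(\pi_\gamma(a),r_0)$, where $r_0$ equals $a$ on $Z_0$ and $1$ elsewhere. Below $c^\circ$, define

$$\Phi(y,u)=\dot z^{\,H(\Gamma,(0,y,u))}\qquad(y,u\in2^\omega).$$

For each $m$, some $r\in\Gamma$ has all its values on $Z_0$ deciding $\dot z{\restriction}m$. So $\Phi$ is continuous, and its code gives the same formula in all outer models. It is injective, because distinct points give mutually generic filters containing $a$.

Extend the map $\Phi(y,u)\mapsto y$ from its compact domain to a continuous $f:2^\omega\to2^\omega$. The identity $f(\Phi(y,u))=y$ persists in outer models.

Now let $C,c,\dot y$ be given. Obtain $D$ by inserting into $C$, at level $\delta$, Cohen forcing for a point $(n,u)\in\omega\times2^\omega$. By Lemma 3, $D$ is good and $C\sqsubseteq D$. By Lemma 11(a),

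$$H^*=H(\Gamma,(n,y,u))$$

is an $A$-generic filter over $V$ that extends $U$. Hence $\iota(b)=[\![b\in\dot H^*]\!]$ defines a homomorphism $\iota:A\to D$ that fixes $A_\gamma$.

We have $\iota(b)\le\pi_\gamma(b)$. By Lemma 11(b), every element of $C^+$ below $\pi_\gamma(b)$ is compatible with $\iota(b)$, by a suitable choice of $n$. Therefore

$$\pi_\eta(\iota(b))=\pi_\gamma(b)\qquad(\beta\le\eta<\delta).$$

It follows that $\iota$ is injective and commutes with all projections. Identify $A$ with its image. Then $A\cap C=A_\gamma$.

To prove $A\sqsubseteq D$, let $(K_i)$ be $\tau$-generic for $D$. Since $C^\circ\sqsubseteq D$, Lemma 3 shows that the family $U_i=K_i\cap A_\gamma$ is $\tau$-generic for $A_\gamma$. It also shows that the filters $\Gamma_\sigma$, one for each $\gamma$-block, are mutually generic over $M=V[(U_i)]$.

Each $\delta$-block $\rho$ lies in a $\gamma$-block $\sigma$ and determines a point $w_\rho=(n_\rho,y_\rho,u_\rho)$, with

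$$K_i\cap A=H(\Gamma_\sigma,w_\rho)\qquad(i\in\rho).$$

The reals $u_\rho$ are mutually Cohen, so the points $w_\rho$ are distinct. By Lemma 11(a), these filters are mutually generic over $M$.

For families on $A$, an edge labelled in $[\gamma,\delta)$ requires only agreement on $A_\gamma$, while an edge labelled at least $\delta$ requires equality. Hence $A^\sigma/U_\sigma\simeq\prod_{\rho\subseteq\sigma}A/U_\sigma$. By Lemma 2, $(K_i\cap A)$ is $\tau$-generic for $A$, as required.

Finally, $d=c\wedge[\![\dot n=0]\!]$ is nonzero, lies below $a$, and forces $z=\Phi(y,u)$. So it forces $f(z)=y$. Apply (R2). ∎

**Proposition 13.** *In $W$, let $S\subseteq\{\delta<\lambda:\operatorname{cf}\delta=\kappa\}$ be stationary, and let $z_\delta\in2^\omega$ have level $\delta$ for each $\delta\in S$. Then some continuous $f:2^\omega\to2^\omega$ maps $\{z_\delta:\delta\in S\}$ onto $2^\omega$.*

*Proof.* Work in $V$, and let $(A,a)$ force the hypothesis. For stationarily many $\delta$ there is an extension $(A(\delta),a_\delta)$ forcing $\delta\in\dot S$. We may assume that $A\subseteq\delta\times\kappa$, that $A(\delta)$ is $\delta$-prepared, and that this extension identifies $z_\delta$ with a nice $A(\delta)_\delta$-name $\dot z_\delta$. Choose $\gamma_\delta<\delta$ such that the levels of $A(\delta)$ are constant on $[\gamma_\delta,\delta)$.

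By Fodor's lemma and $\kappa^{<\kappa}=\kappa$, there is a stationary set $S'$ on which $\gamma_\delta=\gamma$ and $A(\delta)_\gamma=A^*$ are constant, and on which the triples

$$\big(A(\delta)_\delta,\ \pi_\delta(a_\delta),\ \dot z_\delta\big)$$

are isomorphic over $A^*$. These triples satisfy the hypotheses of Lemma 12, and one choice of $C^\circ,c^\circ,\dot f$ works for all of them. We have $A\sqsubseteq A^*$ by (R1), and $c^\circ\le\pi_\gamma(a_\delta)\le a$. So $(C^\circ,c^\circ)$ extends $(A,a)$.

Let $(C,c)$ be any further extension, with a $C$-name $\dot y$ for an element of $2^\omega$. Choose $\delta\in S'$ and $\beta\in[\gamma,\delta)$ with $C=C_\beta$. Lemma 12 gives a tower $D=D_\delta$ extending both $C$ and $A(\delta)_\delta$, and a nonzero $d\le c\wedge\pi_\delta(a_\delta)$ forcing $\dot f(\dot z_\delta)=\dot y$.

Let $D'$ be the amalgam of $D$ and $A(\delta)$ at $\delta$. It is good because $A(\delta)$ is $\delta$-prepared. The towers $C$ and $A(\delta)$ meet in $A^*$, both as sets and inside $D'$. So $D'$ can be taken to be a condition extending both.

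The element $d\wedge a_\delta$ is nonzero. The pair $(D',d\wedge a_\delta)$ extends $(C,c)$ and forces both $\delta\in\dot S$ and $f(z_\delta)=y$. By density, $(C^\circ,c^\circ)$ forces that $\dot f$ is as required. ∎

## 7. Strong measure zero

Propositions 10 and 13 already give (M), as shown in §8. To obtain part (2) of the theorem as well, we strengthen $\sqsubseteq$.

A **test** of $A$ is a triple $(\eta,\dot h,\dot e)$, where $\dot h$ is an $A_\eta$-name for a sequence of positive integers and $\dot e$ is an $A_{\eta+1}$-name for an element of $\omega^\omega$. A *witness* consists of $c\in A_\eta$ and $a_0,\dots,a_l\in A_{\eta+1}$ such that, for some $n$,

$$c\Vdash\dot h(n)=l,\qquad a_j\Vdash\dot e(n)=j\quad(j\le l).$$

The test is **full in** $B\sqsupseteq A$ if for every $b\in B^+$ there is a witness with

$$m(b):=c\wedge\bigwedge_{j\le l}\pi_\eta(b\wedge a_j)\ne0.\tag{2}$$

It suffices to check (2) for a dense set of $b$. Fullness depends only on $B_{\eta+1}$, since $m(b)=m(\pi_{\eta+1}(b))$. If $A_\eta=A_{\eta+1}$, no test at $\eta$ is full, since $m(b)\le a_0\wedge a_1=0$.

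Allowing witnesses from $B$ does not change the notion. Suppose that such a witness satisfies (2), and take a $B_\eta$-generic $U$ containing $m(b)$. Then $U$ contains an element of $A_\eta$ forcing $\dot h(n)=l$. Each $b\wedge a_j$ is compatible in $B/U$ with an element of $A_{\eta+1}$ forcing $\dot e(n)=j$. These elements form a witness from $A$ that satisfies (2).

Write $A\sqsubseteq^*B$ if $A\sqsubseteq B$ and every test that is full in $A$ is full in $B$.

**Lemma 14.** *All results of §§2–6 hold with $\sqsubseteq^*$ in place of $\sqsubseteq$.*

*Proof.* The observations above give (R1), (R2), Lemma 2, and the passage to unions of chains in Lemma 6. It remains to check that the four constructions of extensions preserve a full test $(\eta,\dot h,\dot e)$ of $A$.

*Lemma 3.* Here $\eta<\gamma$, and $\pi_\eta((b,\dot q)\wedge a_j)=\pi_\eta(b\wedge a_j)$. So a witness for $b$ works for $(b,\dot q)$.

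*Lemma 4.* If $\eta<\gamma$, use $A_\gamma\sqsubseteq^*C=D_\gamma$. Suppose that $\eta\ge\gamma$, and let $c'\wedge b\ne0$, where $c'\in C$ and $b\in A$. As the witness varies, the elements $m(b)$ are predense below $\pi_\eta(b)$ in $A_\eta$. This follows by applying fullness to $b\wedge c''$ for each nonzero $c''\le\pi_\eta(b)$ in $A_\eta$. Since $A_\eta$ is regular in $D$, one of these elements meets $c'$. For that witness, $m(c'\wedge b)=c'\wedge m(b)\neq0$.

*Lemma 9.* Given $p=(b,s,F)$, choose a witness with $m(b)\neq0$. The claim in that proof gives reductions $(\pi_\eta(b\wedge a_j),s,F_j)$ of the conditions $(b\wedge a_j,s,F)$. Then $(m(b),s,\bigcup_jF_j)$ is a condition below $m(p)$.

*Lemma 12.* Since $\delta$ is a limit, $A_\eta=A_{\eta+1}$ for all $\eta\ge\gamma$. So the test is a test of $A_\gamma$, and $A_\gamma\sqsubseteq^*C^\circ\sqsubseteq^*C\sqsubseteq^*D$.

All the other arguments use only these facts. ∎

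From now on, $\mathbb A$ is ordered by $\sqsubseteq^*$, and $W$ is the resulting model.

**Proposition 15.** *In $W$, every set of at most $\kappa$ reals has strong measure zero.*

*Proof.* Let $h\in W_\eta$ be a sequence of positive integers. We first find $e\in\omega^\omega$ such that every $v\le h$ in $W_\eta$ agrees with $e$ somewhere.

Given a condition $A$ with an $A_\eta$-name $\dot h$, add a Cohen real $\dot e\in\omega^\omega$ at level $\eta+1$, as in Lemma 7. The test $(\eta,\dot h,\dot e)$ is full. Indeed, for a condition $(b,t)$ with Cohen part $t$, take $n=|t|$, an element $c\le\pi_\eta(b)$ of $A_\eta^+$ deciding $\dot h(n)$, and $a_j=[\![\dot e(n)=j]\!]$.

The test remains full in every stronger condition $B$. Given $b\in B^+$ and a $B_\eta$-name $\dot v\le\dot h$, choose a witness satisfying (2). Choose a nonzero $c'\le m(b)$ in $B_\eta$ that decides $\dot v(n)=j$. Then $c'\wedge b\wedge a_j$ is nonzero and forces $\dot v(n)=\dot e(n)$. By density, the required $e$ exists.

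Now let $X\subseteq[0,1]$ have size at most $\kappa$, and let $\varepsilon_n>0$ be given. Choose $h(n)\geq1$ with $1/(h(n)+1)<\varepsilon_n$, and choose $\eta$ such that $W_\eta$ contains $h$ and every point of $X$. Divide $[0,1]$ into equal closed intervals $I_{n,0},\dots,I_{n,h(n)}$.

For each $x\in X$ there is $v\le h$ in $W_\eta$ with $x\in I_{n,v(n)}$ for all $n$. So the intervals $I_{n,e(n)}$, for those $n$ with $e(n)\le h(n)$, cover $X$. The result for $\mathbb R$ follows by taking countable unions. ∎

## 8. Proof of the theorem and the corollary

Work in $W$. Cofinalities are preserved, and $\mathfrak c=\lambda$ by Lemma 7.

**(M).** Let $X\subseteq2^\omega$ have size $\lambda$. For each $\delta$ of cofinality $\kappa$, choose $z_\delta\in2^\omega$ of level $\delta$ and $x_\delta\in X\setminus W_\delta$. By Proposition 10, $g_\delta(x_\delta)=z_\delta$ for some continuous $g_\delta$ coded in $W_0$. There are at most $\kappa$ such functions, so $g_\delta=g$ on a stationary set $S$. Proposition 13 gives $f$ with

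$$(f\circ g)[X]\supseteq f[\{z_\delta:\delta\in S\}]=2^\omega.$$

**The Grinzing property.** We argue as in [10]. If $X\subseteq2^\omega$ has size $\mathfrak c$, choose a continuous $f$ on $2^\omega$ with $f[X]=2^\omega\times2^\omega$. The sets $f^{-1}[\{t\}\times2^\omega]$ are pairwise disjoint and compact, and each contains $\mathfrak c$ points of $X$. In particular:

> (†) For every countable $N\subseteq2^\omega$, some compact set disjoint from $N$ contains $\mathfrak c$ points of $X$.

**Part (1).** Let $X\subseteq\mathbb R$ have size $\mathfrak c$. After translating and passing to a subset, assume that $X\subseteq[0,1]$. Let $\varphi:2^\omega\to[0,1]$ be binary evaluation.

By (†), there is a compact $K\subseteq2^\omega$ on which $\varphi$ is injective and which contains $\mathfrak c$ points of $\varphi^{-1}[X]$. By (M), choose $f$ mapping these points onto $2^\omega$. By Tietze's theorem, $\varphi\circ f\circ(\varphi{\restriction}K)^{-1}$ extends to a compactly supported continuous map $\mathbb R\to[0,1]$. This map is uniformly continuous and sends $X$ onto $[0,1]$.

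**Part (2).** Uniformly continuous maps preserve strong measure zero. So by (1), no set of size $\mathfrak c$ has strong measure zero. Proposition 15 gives the converse.

**Part (3).** Lemma 8 gives the stated form of Martin's Axiom, and hence $\mathfrak p\ge\kappa$.

Suppose that $\mathfrak d=\mathfrak c$. Enumerate $\omega^\omega$ in type $\mathfrak c$, and choose $x_\alpha$ not eventually dominated by any of the first $\alpha$ functions. The resulting set has size $\mathfrak c$ and meets each compact subset of $\omega^\omega$ in fewer than $\mathfrak c$ points. Since $\omega^\omega$ is homeomorphic to a co-countable subset of $2^\omega$, this contradicts (†). Thus $\kappa\le\mathfrak p\le\mathfrak d\le\kappa$.

**Separable metrizable spaces.** Let $X\subseteq[0,1]^\omega$ have size $\mathfrak c$. If some coordinate projection of $X$ has size $\mathfrak c$, apply (1). Otherwise every projection is zero-dimensional, so $X$ embeds in $2^\omega$ and (M) applies. ∎

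The construction always makes $\mathfrak c$ the successor of a regular cardinal. It does not decide whether (M) can hold when $\mathfrak c$ is a limit cardinal or the successor of a singular cardinal.
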